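\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,cite}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\up}{{\uparrow}}
\newcommand{\dn}{{\downarrow}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\DeclareMathOperator*{\Res}{Res}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Exact connection probabilities of critical bond percolation in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the law of the connections among any finite set of vertices for critical bond percolation on the infinite square, triangular and honeycomb lattices. The answer is a finite sum of residues. On $\mathbb Z^2$ every connection probability has the form $(a+b\sqrt3)/2^k$ with integers $a,b,k$, and it is a dyadic rational if the vertices lie on one diagonal. On the other two lattices it lies in the cubic field generated by $2\sin(\pi/18)$. The proof shows that the link pattern around a slit satisfies a $q$-deformed Knizhnik-Zamolodchikov system, and that this system has only one solution of slow growth.
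\end{abstract}
{\footnotesize\tableofcontents}

\section{Introduction}

Critical bond percolation on $\mathbb Z^2$ is now well understood at large distances. The height function of the associated six-vertex model converges to the Gaussian free field \cite{DKLM}, and convergence of the interfaces to SLE$_6$ has been announced in \cite{OAI}. Such results do not give the value of the most basic lattice quantity, the probability $P(x\leftrightarrow y)$ that two given vertices are connected. This event depends on infinitely many bonds, and there are no free fermions to turn its probability into a determinant.

De Gier, Nienhuis and Ponsaing \cite{dGNP} showed that exact lattice calculations are nevertheless possible. Under a factorisation hypothesis, they obtained one observable, the current across a strip, from the $q$-deformed Knizhnik-Zamolodchikov ($q$KZ) equation. Here we compute, without any hypothesis, \emph{all} local observables in the full plane. We call an event \emph{local} if it depends only on the states of finitely many bonds and on the connections, through the whole lattice, among finitely many vertices of the lattice and of its dual. An example is the event that two given points lie on the same cluster hull, whose probability is the mean point-contact conductance at the spin quantum Hall transition, up to a factor 2 \cite{GLR}.

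Few such probabilities were known. Duality gives $3/4$ for nearest neighbours in $\mathbb Z^2$. Conjectures of Mitra and Nienhuis \cite{MN} imply $11/16$ for next-nearest neighbours. This was confirmed numerically by Hu, Bl\"ote, Ziff and Deng \cite{HBZD}, who also derived the nearest-neighbour values on the triangular and honeycomb lattices. Cantini \cite{Cantini} computed finite size emptiness formation probabilities of the XXZ chain, which correspond to one component of the vector studied below. For connections between boundary points of a half-plane, Romik \cite{Romik} conjectured that all probabilities are dyadic, and proved this in some cases.

Our formula belongs to the family of multiple integrals proposed by Jimbo and Miwa \cite{JM} for the XXZ chain. That such integrals reduce to finitely many residues at a cube root of unity was used for spin correlations in \cite{KMST}, and our integrand resembles that of \cite{RSZ}. The reduced $q$KZ equation and the study of its poles come from \cite{BJMST}, and its finite size version from \cite{AK}. The main new step is to prove that percolation is in fact described by such a formula. This requires estimates for complex spectral parameters which are uniform in the system size (Section~\ref{sec:rec}), and a uniqueness theorem at the root of unity (Section~\ref{sec:unique}).

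\section{The loop model for percolation}

Draw one of the three lattices together with its dual, and join every vertex to the adjacent dual vertices. This tiles the plane with rhombi. The diagonals of a rhombus are a bond and its dual, exactly one of which is open. On each rhombus draw two arcs which join the midpoints of adjacent sides and avoid the open diagonal. Throughout,
\[
\lambda=\pi/3,\qquad \omega=\e^{\ii\lambda/2}.
\]
The rhombi are independent, and at criticality the arcs cut off the two corners of angle $3v$ with probability
\begin{equation}\label{weight}
\sin(\lambda-v)/\sin(\lambda+v).
\end{equation}
This equals $1/2$ for $v=\lambda/2$, and $p_c=2\sin(\pi/18)$ for $v=2\lambda/3$. The arcs form the hulls of the clusters.

We use the following result of Grimmett and Manolescu \cite{GM}. For these three lattices, and for any tiling by rows and columns of rhombi with angles bounded away from $0$ and $\pi$, large rectangles of fixed shape have open and dual crossings with probability bounded below. In particular all hulls are almost surely closed.

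\subsection{Link patterns around a slit}

Rotate the plane so that no side of a rhombus is horizontal. A \emph{slit} is an upward path of $m$ sides. If its $k$th side makes an angle $3u_k$ with the negative horizontal axis, we call $u_k\in(0,\lambda)$ the parameter of that side. Cutting the hulls along the slit leaves $2m$ loose ends, or \emph{legs}. We number them upwards along the right bank and then downwards along the left bank. The exterior of the slit joins the legs in a non-crossing pairing $\pi$, called a link pattern.

Let $W_m\subset(\mathbb C^2)^{\otimes2m}$ be spanned by the states with $m$ down spins, and represent $\pi$ by
\begin{equation}\label{embed}
\ket\pi=\bigotimes_{(i<j)\in\pi}\big(\omega\ket{\dn_i\up_j}+\omega^{-1}\ket{\up_i\dn_j}\big)\in W_m .
\end{equation}
The entries of $\omega^{-m}\ket\pi$ lie in $\mathbb Z[\omega^2]$. The lexicographically first nonzero entry, in which every arc opens with $\dn$, equals $1$ and determines $\pi$. Hence the coefficients of a combination of the $\ket\pi$ are recovered from its components by a unitriangular system.

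\subsection{Main result}

Attach to the legs the \emph{rapidities}
\begin{equation}\label{nested}
(\beta_1,\dots,\beta_{2m})=(u_1,\dots,u_m,\,u_m-\lambda,\dots,u_1-\lambda).
\end{equation}
For $1\le a\le 2m$ define a function and a residue operation by
\[
f_a(\alpha)=\frac{(-1)^{a-1}\,\e^{\ii(2\alpha-\beta_a)}}{\prod_{i\le a}\sin(\alpha-\beta_i)\prod_{i\ge a}\sin(\alpha-\beta_i+\lambda)},
\qquad
\mathcal R_a=\sum_{i\le a}\Res_{\alpha=\beta_i}-\sum_{i\ge a}\Res_{\alpha=\beta_i-\lambda}.
\]
Let $G(\beta)\in W_m$ be the vector whose component with down spins at $a_1<\dots<a_m$ is
\begin{multline}\label{formula}
\Big(\frac{\ii\sin\lambda}{2}\Big)^m\e^{-\ii(u_1+\dots+u_m)}\,
\frac{\prod_{i<j}\sin(\lambda+\beta_i-\beta_j)}{\prod_{k\ne l}\sin(\lambda+u_k-u_l)}\\
\times\mathcal R_{a_1}\cdots\mathcal R_{a_m}
\Big[\prod_{k<l}\sin(\alpha_k-\alpha_l)\sin(\alpha_k-\alpha_l+\lambda)\prod_{k=1}^m f_{a_k}(\alpha_k)\Big].
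\end{multline}
Here $\mathcal R_{a_k}$ acts on $\alpha_k$, and the $u_k$ are generic, so that all poles are simple. We will see that $G$ stays regular when parameters coincide.

\begin{theorem}\label{thm:1}
For critical bond percolation on the square, triangular or honeycomb lattice, the link pattern around any slit satisfies $\sum_\pi P(\pi)\ket\pi=G(\beta)$.
\end{theorem}

\begin{theorem}\label{thm:2}
The probability of every local event follows from \eqref{formula} by a finite calculation. On the square lattice it belongs to $\mathbb Z[\frac12,\sqrt3]$. For connections among vertices on one diagonal of $\mathbb Z^2$ it belongs to $\mathbb Z[\frac12]$. On the triangular and honeycomb lattices it belongs to $\mathbb Q(p_c)$.
\end{theorem}

For example, if $m=2$ and $x=u_2-u_1$, the two sides lie on the same hull with probability
\[
\frac{3}{8\sin x}\Big(\frac1{\sin(x-\lambda)}+\frac1{\sin x}+\frac1{\sin(x+\lambda)}-3\cot3x\Big).
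\]
This is also the probability that the ends of the slit are connected. It equals $3/4$ at $x=\lambda/2$, and $11/16$ at $x=0$. At $x=\lambda/3$ it gives $0.714274\ldots$ for neighbours on the triangular lattice. For a straight slit with $m=3$, the sides lie on three different hulls with probability $5/128$, and on a single hull with probability $53/128$.

\subsection{Inhomogeneous weights}

Let the cap $c_i$ contract legs $i,i+1$ with $\omega\bra{\dn\up}+\omega^{-1}\bra{\up\dn}$. Its transpose, the cup $c_i^t$, inserts an arc. Since $c_ic_i^t=c_{i\pm1}c_i^t=1$, a planar diagram defines an operator which depends only on its connectivity. Put $e_i=c_i^tc_i$. By \eqref{weight}, a rhombus acts as
\[
R_i(v)=\frac{\sin(\lambda-v)+\sin v\;e_i}{\sin(\lambda+v)} .
\]
The numerator equals $\sin(\lambda-v)$ on $\up\up$ and $\dn\dn$, and on $(\dn\up,\up\dn)$ it is
\begin{equation}\label{sixv}
\begin{pmatrix}\e^{\ii v}\sin\lambda&\sin v\\ \sin v&\e^{-\ii v}\sin\lambda\end{pmatrix}.
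\end{equation}
The operator $R_i(v)$ is $\pi$-periodic, bounded as $\Im v\to\pm\infty$, and has simple poles at $v\equiv-\lambda$. It satisfies the Yang-Baxter equation, $R_i(v)R_i(-v)=1$, $R_i(0)=1$ and $R_i(\lambda)=e_i$.

Whenever legs with rapidities $\beta_i,\beta_{i+1}$ cross, we apply $R_i(\beta_i-\beta_{i+1})$. The identity $R_1(v)R_2(v+\lambda)c_1^t=c_2^t$, with its mirror image and their transposes, gives the \emph{pull-through rule}: a leg which crosses both ends of a cup with rapidities $(\beta,\beta+\lambda)$, or both ends of a cap with rapidities $(\beta+\lambda,\beta)$, can be pulled off.

Finally, let $\rho$ move the first spin to the last position and multiply by $\omega^{2}$ if that spin is $\up$, and by $\omega^{-2}$ if it is $\dn$. On the vectors \eqref{embed} this is the rotation of link patterns.

\subsection{The cylinder and its groundstate}

Take a cylinder of even circumference $L$, built from rows of tiles $R(u)$. The transfer matrices $T(u)$ commute. The link pattern on the boundary of a half-infinite cylinder therefore has a law $\Psi$ with $T(u)\Psi=\Psi$ for all complex $u$. By reflection this law is the same for the upper and the lower half.

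Regard the probability vector $\Psi$ as a spin vector through \eqref{embed}. It is then the groundstate of the twisted XXZ chain at $\Delta=-\frac12$. We need its Hermitian norm, which is known \cite{DZZ,Cantini}:
\begin{equation}\label{norm}
\|\Psi\|^2=\frac{A_{\rm HT}(L)}{A(L/2)^2}=\prod_{j=0}^{L/2-1}\frac{3j+2}{3j+1}=O(L^{1/3}).
\end{equation}
Here $A$ and $A_{\rm HT}$ count ordinary and half-turn symmetric alternating sign matrices.

Place $m$ rows with parameters $u_1,\dots,u_m$, from bottom to top, between two half-infinite cylinders, and cut these rows along a slit. Let $D_L(u_1,\dots,u_m)\in W_m$ be the law of the link pattern around it. Equivalently, $D_L$ describes an $m\times L$ rectangle with independent copies of $\Psi$ attached above and below. The left ends of the rows are the legs $1,\dots,m$. For complex parameters $D_L$ is still a combination of link patterns, holomorphic for $-\lambda<\Re u_k<2\lambda$.

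\section{Symmetries}

By the Yang-Baxter equation two rows can be interchanged:
\begin{equation}\label{exL}
D_L(\dots,u_{k+1},u_k,\dots)=R_k(u_k-u_{k+1})R_{2m-k}(u_{k+1}-u_k)\,D_L(\dots,u_k,u_{k+1},\dots).
\end{equation}
If the top or bottom row is closed up again, it is absorbed by $\Psi$:
\begin{equation}\label{clL}
c_mD_L=D_L(u_1,\dots,u_{m-1}),\qquad c_{2m-1}\rho\,D_L=D_L(u_2,\dots,u_m).
\end{equation}

The limit $L\to\infty$ has one more symmetry. To state it, call a \emph{word} any sequence in which each label $1,\dots,m$ occurs twice. The two legs with label $k$ are \emph{partners}. The first has rapidity $u_k$ and the second $u_k-\lambda$. The \emph{nested} word is the one in \eqref{nested}.

A \emph{solution} of size $m$ assigns to each word a meromorphic function of $u\in\mathbb C^m$ with values in $W_m$, written $h(\beta)$, such that
\begin{align}
h(\dots,\beta_{i+1},\beta_i,\dots)&=R_i(\beta_i-\beta_{i+1})\,h(\beta)\quad\text{if $i,i+1$ are not partners},\label{E}\\
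h(\beta_2,\dots,\beta_{2m},\beta_1-2\lambda)&=\rho\,h(\beta).\label{C}
\end{align}
The left side of \eqref{C} refers to the rotated word, with $u_k$ replaced by $u_k-\lambda$ for the label $k$ of the first leg. Solutions of successive sizes may be related by the recursion
\begin{equation}\label{Rec}
c_i\,h(\beta)=h(\dots,\beta_{i-1},\beta_{i+2},\dots)\quad\text{if $i,i+1$ are partners},
\end{equation}
starting from $h=1$ in size zero. We call a solution \emph{null} if the left side of \eqref{Rec} always vanishes.

By the Yang-Baxter equation and $R(v)R(-v)=1$, any function on the nested word extends uniquely to all words so that \eqref{E} holds. Equation \eqref{C} is then equivalent to difference equations for the nested word,
\begin{equation}\label{diff}
h(\dots,u_k-\lambda,\dots)=A_k\,h(\dots,u_k,\dots),\qquad k=1,\dots,m.
\end{equation}
The operator $A_k$ moves the first leg of $k$ to the front, applies $\rho$, and moves both legs of $k$ to the left until the word is nested again. It is a product of $\rho$ and, for each $j\ne k$, one factor $R(u_j-u_k)$ and one factor $R(u_j-u_k+\lambda)$. Hence
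\begin{equation}\label{poles}
\begin{array}{ll}
A_k&\text{has poles only at }u_k-u_j\equiv\pm\lambda\pmod\pi,\\
A_k^{-1}&\text{has poles only at }u_k-u_j\equiv0,\,2\lambda\pmod\pi.
\end{array}
\end{equation}

Let $S=\{0\le\Re u\le\lambda\}$, with interior $S^\circ$. A solution is \emph{tame} if, for the nested word, it is holomorphic near $S^m$ and is $O(\e^{|\Im u_k|/2})$ on $S$ as a function of each $u_k$. The bound must be uniform when the other variables lie in a compact subset of $S^\circ$.

\section{Recursion relations}\label{sec:rec}

In this section we show that every subsequential limit of $D_L$ is a tame solution. We write $F_L(u)=D_L(u_1,\dots,u_{m-1},u)$ and $A(u)=A_m$.

\subsection{The difference equation at finite size}

\begin{lemma}\label{lem:bounds}
Let $u_1,\dots,u_{m-1}$ range over a compact set $K\subset S^\circ$. There are $C$ and $0<\delta\le\lambda/4$, independent of $L$, such that
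\begin{align}
|F_L(u)|&\le CL^{1/3}\e^{|\Im u|}&&(u\in S),\label{P1}\\
|F_L(u-\lambda)-A(u)F_L(u)|&\le CL^{1/3}\e^{2|\Im u|}\,\big|\tan\tfrac32(u-\lambda)\big|^L&&(|\Re u-\lambda|\le\delta).\label{P2}
\end{align}
Moreover $A(u)^{\pm1}$ is bounded for $|\Re u-\lambda|\le\delta$.
\end{lemma}

\begin{proof}
The last statement follows from \eqref{poles} if $\delta$ is small. A row with prescribed spins at its two ends is an operator on $(\mathbb C^2)^{\otimes L}$. Up to a power of $\omega$, a component of $D_L$ is $\Psi^tM\Psi$, where $M$ is a product of $m$ such operators. By Appendix~\ref{ap:norm} each has norm at most $\e^{|\Im u_k|}$ on $S$. With \eqref{norm} this gives \eqref{P1}.

For \eqref{P2} consider $X=D_L(u_1,\dots,u_{m-1},u,u-\lambda)$, and number the four legs of the top two rows $1,\dots,4$. If legs $1,2$ are joined, the pull-through rule carries the arc across all columns, and legs $3,4$ are joined as well. Thus $(1-e_3)e_1X=0$, and
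\[
X=Y+c_3^tc_3X,\qquad Y=(1-e_1)(1-e_3)X .
\]
By Appendix~\ref{ap:norm} and \eqref{norm}, $Y$ obeys the bound in \eqref{P2}. Closing the top row gives
\[
F_L(u)=c_2X=c_2Y+c_3X .
\]
Alternatively we can move the row $u$ to the bottom and close it there, which by \eqref{exL} and \eqref{clL} gives $F_L(u-\lambda)$. By the pull-through rule, this operation is the same as carrying leg $1$ round the legs of the first $m-1$ rows and joining it to leg $4$. It is therefore bounded, and it maps $c_3^tc_3X$ to $A(u)c_3X$. Hence $F_L(u-\lambda)=A(u)F_L(u)+O(|Y|)$.
\end{proof}

For $|\Re v|\le\lambda/4$ we have $|\tan\frac32v|\le1-c\,\e^{-3|\Im v|}$ with $c>0$. So the right side of \eqref{P2} tends to zero uniformly for $|\Im u|\le\frac14\log L$.

\subsection{The infinite lattice}

The bound \eqref{P1} diverges with $L$. We improve it using the spectrum of $A$ at infinity.

As $\Im u\to+\infty$, every factor $R_i$ in $A(u)$ tends to $g_i=\e^{\ii\lambda}+\e^{-\ii\lambda}e_i$. With these crossings a leg can be pulled off any arc, and $g_ic_i^t=c_i^t$. Carrying one leg round all the others is therefore the identity on link patterns. Since $A$ omits only the crossing with the partner, $A(+\ii\infty)=g_m^{-1}$ on the span of the link patterns. This operator is diagonalisable, with eigenvalues among $1$ and $\e^{-\ii\lambda}$.

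\begin{lemma}\label{lem:limit}
Every subsequence of $(D_L)$ has a further subsequence which converges on $(S^\circ)^m$ to the nested component of a tame solution.
\end{lemma}

\begin{proof}
Put $w_L(t)=\max(\e^{|t|/2},L^{-1/4}\e^{4|t|})$. Let $u_1,\dots,u_{m-1}\in K$, possibly depending on $L$, and suppose that $F_L$ is bounded on the real interval $[\lambda/3,2\lambda/3]$ uniformly in $L$. We claim that
\begin{equation}\label{NL}
N_L=\sup_{u\in S}\frac{|F_L(u)|}{w_L(\Im u)}\quad\text{is bounded.}
\end{equation}
Suppose instead that $N_L\to\infty$ along a subsequence. Choose points where the ratio is at least $N_L/2$, and let $t_L$ be their imaginary parts. By \eqref{P1} the ratio is at most $CL^{7/12}\e^{-3|\Im u|}$, so $|t_L|\le\frac15\log L$ for large $L$. The functions
\[
F_L(u+\ii t_L)\big/\big(N_L\,w_L(t_L)\big)
\]
are locally bounded on $S$, and by \eqref{P2} also on a neighbourhood of $S$. A subsequence converges there to a holomorphic function $f\ne0$.

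If $t_L$ stays bounded, then $f$ vanishes on an interval, which is impossible. Otherwise we may assume $t_L\to+\infty$, the other sign following by complex conjugation of the coefficients of the link patterns. Then
\[
f(u-\lambda)=g_m^{-1}f(u),\qquad |f(u)|\le\max(\e^{\Im u/2},\e^{4\Im u})\quad(u\in S).
\]
The first relation gives a Fourier series $f=\sum f_n\e^{\ii nu}$ with $n\equiv0,1\pmod 6$. The bound as $\Im u\to-\infty$ forces $f_n=0$ for $n\ge0$. The bound as $\Im u\to+\infty$ forces $f_n=0$ for $n\le-5$. No value of $n$ remains, and this contradiction proves \eqref{NL}.

When all parameters are real and in $S^\circ$, $D_L$ is a probability vector. By \eqref{exL} any variable can be moved to the top row. Induction on the number of non-real variables, using \eqref{NL}, therefore shows that $D_L$ is bounded on compact subsets of $(S^\circ)^m$, uniformly in $L$. So \eqref{NL} holds uniformly over $K$, and for each variable in turn.

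By Montel's theorem and \eqref{P2}, a subsequence converges near every point with one coordinate in $S$ and the others in $S^\circ$. The limit has the required growth and satisfies \eqref{diff} for $k=m$, hence for all $k$ by \eqref{exL}. By \eqref{poles} it extends holomorphically to $-\lambda<\Re u_k<2\lambda$ in any one variable, while the others stay in $S^\circ$. Bochner's tube theorem extends it to the convex hull of this region, which contains a neighbourhood of $S^m$. Finally \eqref{diff} continues it meromorphically to $\mathbb C^m$, one variable at a time.
\end{proof}

\section{Solution}

\subsection{The residue formula}\label{sec:res}

Formula \eqref{formula} makes sense for every word. We show that it satisfies \eqref{E}, \eqref{C} and \eqref{Rec}. The expression in square brackets changes sign under $\alpha_k\to\alpha_k+\pi$, because $f_a$ has $2m+1$ sines in its denominator.

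For a label with parameter $u$, the operation $\mathcal R_a$ takes the residue at $u$ with sign $+$ and that at $u-2\lambda$ with sign $-$, whenever these poles occur. The pole at $u-\lambda$ has sign $-$ if $a$ is at or before the first leg of the label, and sign $+$ if $a$ is at or after the second. Otherwise it is absent.

\paragraph{Exchange.}
Let $i,i+1$ not be partners and put $v=\beta_i-\beta_{i+1}$. By the last remark, one residue operation serves for $a=i$ and $a=i+1$, before and after the exchange. The exchange multiplies the prefactor by $\sin(\lambda-v)/\sin(\lambda+v)$, and does not change $f_a$ for $a\ne i,i+1$. This proves \eqref{E} when both spins are up.

If one spin is down, then up to a common symmetric factor $(f_i,f_{i+1})$ equals
\[
\big(\e^{-\ii\beta_i}\sin(\alpha-\beta_{i+1}),\ -\e^{-\ii\beta_{i+1}}\sin(\alpha-\beta_i+\lambda)\big).
\]
By the addition formulas, the exchange multiplies this vector by the matrix \eqref{sixv} divided by $\sin(\lambda-v)$, as required.

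If both spins are down, with variables $\alpha,\alpha'$, the non-symmetric factor is $\sin(\alpha-\beta_{i+1})\sin(\alpha'-\beta_i+\lambda)$. Under the exchange it changes by $\sin v\,\sin(\alpha-\alpha'-\lambda)$. After multiplication by $\sin(\alpha-\alpha')\sin(\alpha-\alpha'+\lambda)$ this is antisymmetric in $\alpha,\alpha'$, so it contributes zero.

\paragraph{Rotation.}
Let $\beta'=(\beta_2,\dots,\beta_{2m},\beta_1-2\lambda)$, let $u=\beta_1$, and put $x=u-u_l$ for another label $l$. The numerator and denominator of the prefactor are both multiplied by $\sin x/\sin(\lambda-x)$ for each $l$. The exponential gives a factor $\omega^2$.

For $a>1$ we have $f_{a-1}(\alpha;\beta')=f_a(\alpha;\beta)$. The residue at $\beta_1$ is replaced by minus the residue at $\beta_1-\pi$, which is the same number. This proves \eqref{C} when the first spin is up.

If the first spin is down, we also substitute $\alpha'=\alpha_1-2\lambda$. Then $f_{2m}(\alpha';\beta')=\omega^{-4}f_1(\alpha_1;\beta)$ and
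\[
\sin(\alpha_l-\alpha')\sin(\alpha_l-\alpha'+\lambda)=\sin(\alpha_1-\alpha_l)\sin(\alpha_1-\alpha_l+\lambda).
\]
The residue operations agree, again by antiperiodicity. The total factor is $\omega^{-2}$, as required.

\paragraph{Recursion.}
Let $(\beta_i,\beta_{i+1})=(u,u-\lambda)$ be partners. Then $f_{i+1}=-\omega^2f_i$, and $\mathcal R_i$, $\mathcal R_{i+1}$ differ only in the sign at $u-\lambda$. So the cap acts on the corresponding variable as $-2\omega\Res_{u-\lambda}f_i$. At this point the two-body factors cancel the sines which legs $i,i+1$ contribute to every other $f_a$.

Combining the residue with the numerator of the prefactor leaves a factor $\sin(\lambda+u-\beta_j)$ for each other leg $j$. These cancel the factors of the denominator which contain $u$. The remaining constant is
\[
\frac{\ii\sin\lambda}{2}\cdot\e^{-\ii u}\sin2\lambda\cdot\frac{2\omega\,\e^{\ii(u-2\lambda)}}{\sin^2\lambda}=1,
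\]
which proves \eqref{Rec}.

\subsection{Degree}

We check that $G$ is tame. Take the nested word. The ratio in the prefactor reduces to $\sin^m\lambda\prod_{k\ne l}\sin(\lambda+u_k-u_l)$. The vector $G$ is a rational function of the $\e^{\ii u_k}$, it is invariant under a common shift of the $u_k$, and its poles lie on the hyperplanes $u_k-u_l\in\lambda\mathbb Z$.

At $u_k=u_l$ only residues of equal sign merge. Their sum is a contour integral, so there is no pole. By \eqref{diff} and \eqref{poles} there is then no pole at $u_k=u_l-\lambda$ either. Hence $G$ is holomorphic near $S^m$.

Now let $t=|\Im u_k|\to\infty$ with the other parameters generic. Consider a term in which $r$ of the variables sit at poles belonging to label $k$. Up to constants:
\begin{itemize}
\item the prefactor is bounded by $|\e^{-\ii u_k}|\,\e^{2(m-1)t}$;
\item the two-body factors are bounded by $\e^{2r(m-r)t}$;
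\item each of those $r$ variables contributes at most $|\e^{\ii u_k}|\,\e^{-2(m-1)t}$;
\item each other variable contributes at most $\e^{-2t}$.
\end{itemize}
The total exponent is at most $|r-1|-2(r-1)^2\le0$. Thus $G$ has no pole at $\e^{\ii u_k}=0$ or $\infty$, and is bounded as $t\to\infty$, locally uniformly in the other parameters.

\subsection{Uniqueness}\label{sec:unique}

\begin{lemma}\label{lem:unique}
A tame null solution $h$ of size $m\ge1$ is zero.
\end{lemma}

\begin{proof}
We use induction on $m$. For $m=1$, $h$ is annihilated by $c_1$ and by $c_1\rho=\ii\bra{\up\dn}-\ii\bra{\dn\up}$, so it vanishes.

Let $m\ge2$. We continue $h$ in the variable $u_m$ to the left, and show that no pole appears. Fix $j<m$ and put $v=u_j$, $x=u_m-v$. Let $H(x)$ be the value of $h$ on the word obtained from the nested one by moving the legs of $j$ next to those of $m$. Number the four central legs $1,\dots,4$. Their rapidities are $(v,\,v+x,\,v+x-\lambda,\,v-\lambda)$. The difference equation reads
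\begin{equation}\label{step}
H(x-\lambda)=R_3(\lambda-x)\,B\,R_1(-x)\,H(x),
\end{equation}
where $B$ carries the first central leg round all other labels and returns it as the fourth. At a generic point of a hyperplane $x\in\lambda\mathbb Z$, both $B$ and the change of word are regular and invertible. All orders of vanishing below refer to such points.

Since $h$ is null, $c_2H=0$ and $c_2R_1(-x)R_3(x)H=0$. Expanding the second relation gives
\begin{equation}\label{star}
\sin(\lambda-x)\,c_1H-\sin(\lambda+x)\,c_3H+\sin x\;c_1^tc_1c_3H=0 .
\end{equation}

\emph{Step 1: $H(-\lambda)=0$.} At $x=0$ everything on the right of \eqref{step} is regular, and $R_3(\lambda)=e_3$. So $H(-\lambda)$ lies in the image of $c_3^t$. It is annihilated by $c_2$, and $c_2c_3^t=1$, so it vanishes.

\emph{Step 2: $c_1H'(-\lambda)=0$.} By Step 1 and \eqref{star},
\begin{equation}\label{kappa}
c_1H'(-\lambda)=c_1^t\kappa,\qquad \kappa=c_1c_3H'(-\lambda)\in W_{m-2}.
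\end{equation}
For $m=2$ we show in Appendix~\ref{ap:two} that $\kappa=0$.

For $m\ge3$, define $\kappa$ in the same way for any word in the other $m-2$ labels, by inserting the block of four central legs. As $h$ vanishes at $x=-\lambda$ for all these words, its derivative there obeys the same relations in the other legs as $h$ does. In \eqref{kappa} the cap has rapidities $(v,v-\lambda)$ and the cup has rapidities $(v-2\lambda,v-\lambda)$. By the pull-through rule, $\kappa$ does not depend on where the block is inserted. It follows that $\kappa$ is a null solution of size $m-2$.

This solution is tame when $v$ is close to $\lambda/2$. Indeed, \eqref{step} expresses $\kappa$ through $h$ near $u_m=u_j=v$. There both $B$ and the change of word are holomorphic and bounded for all other parameters near $S$. Cauchy's estimate then controls the derivative. By induction $\kappa=0$ for such $v$, and hence identically.

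\emph{Step 3: no poles.} At $x=-\lambda+\varepsilon$, Steps 1 and 2 give
\[
R_1(-x)H=\frac{\sin\varepsilon\;H-\sin x\;e_1H}{\sin(\lambda-x)}=O(\varepsilon^2).
\]
The factor $R_3(\lambda-x)$ has a simple pole, so $H(-2\lambda)=0$. At $x=-2\lambda$ the only singular factor in \eqref{step} is $R_1$, with a simple pole. So $H$ is regular at $-3\lambda$, and then also at $-4\lambda$.

This holds for every $j$. Hence $h(u_1,\dots,u_{m-1},u_m-\pi)$ is holomorphic near $S^m$. It is again a null solution, since $R$ is $\pi$-periodic. It is tame by the maximum principle, since $A_m$ is bounded away from its poles. We may therefore repeat the argument indefinitely.

Fix generic $u_1,\dots,u_{m-1}\in S^\circ$. We have shown that the nested component of $h$ is holomorphic in the half-plane $\Re u_m\le\lambda$, and vanishes at $u_m=u_1-\lambda-n\pi$ for all $n\ge0$. By \eqref{diff} and the maximum principle it is bounded there by $C^{1+|\Re u_m|}\e^{|\Im u_m|/2}$. The zeros have spacing $\pi$ and the vertical growth rate is less than $1$, so Carlson's theorem gives $h=0$.
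\end{proof}

\subsection{Proof of the main result}

We first show by induction on $m$ that
\begin{equation}\label{conv}
D_L(u_1,\dots,u_m)\longrightarrow G(\beta)\qquad\text{on }(S^\circ)^m .
\end{equation}
Take a subsequential limit as in Lemma~\ref{lem:limit}. By \eqref{exL}, \eqref{clL} and the pull-through rule, it satisfies \eqref{Rec} with $G$ of size $m-1$ on the right. Its difference from $G$ is thus a tame null solution, which vanishes by Lemma~\ref{lem:unique}.

It remains to pass from the cylinder to the three lattices. Call a \emph{lens} the region between two slits with the same endpoints. Any finite set of rhombi lies in a lens. For the square lattice one takes a large rectangle of tiles. The other two lattices share a tiling with three upward directions, and one uses zigzag paths which alternate between the middle direction and an outer one.

Number the legs on the boundary of a lens upwards on the right and downwards on the left. Give two legs the same label if their sides are joined by a chain of rhombi with parallel sides. This defines a word, and we write $G_{\rm lens}$ for the value of $G$ on it.

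Given a slit running through the lens from end to end, we can hand the rhombi to the exterior one at a time until only this slit remains. Each rhombus exchanges two adjacent legs, and by \eqref{weight} it acts on link patterns by exactly the operator in \eqref{E}. If $\mathbf R$ is the product of these operators, then
\begin{equation}\label{lens}
\mathbf R\,G_{\rm lens}=G_{\rm slit}.
\end{equation}
The arguments of all factors lie in $(0,\lambda)$, so $\mathbf R$ is invertible.

\begin{lemma}\label{lem:pos}
$G_{\rm lens}$ is a probability distribution on link patterns.
\end{lemma}

\begin{proof}
Take the slit to be the right boundary, with parameters $u_1,\dots,u_m$. Cut the lens out of a cylinder as follows. The $m$ rows leave its right boundary and cross $L/2$ columns. They are then reordered by $\mathbf R^{-1}$, cross the other $L/2$ columns, and arrive at its left boundary. By the Yang-Baxter equation the exterior is described by $\mathbf R^{-1}D_L$, which tends to $G_{\rm lens}$ by \eqref{conv}.

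Expand $\mathbf R^{-1}$ in diagrams. This writes $\mathbf R^{-1}D_L$ as a finite combination of probability distributions, with coefficients which sum to one and do not depend on $L$. Within a distance of order $L$ from the lens, all of them come from one planar model. To the left and to the right of the lens this model is half of a tiling by rows and columns. Above and below the $m$ rows it is homogeneous.

The crossing estimates of \cite{GM} hold in each of these four regions. By the Harris inequality there are almost surely dual circuits around the lens at infinitely many scales, so no hull is infinite. All the distributions therefore converge to the law of the link pattern in this planar model, and $G_{\rm lens}$ equals that law.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
Take a large lens around the given slit, and extend the slit upwards and downwards to the ends of the lens. Replace the configuration outside the lens by an independent link pattern with law $G_{\rm lens}$, as Lemma~\ref{lem:pos} allows. By \eqref{lens} the link pattern around the extended slit has law $G$. Closing the added sides again, by \eqref{Rec} at the top and by \eqref{C} and \eqref{Rec} at the bottom, gives the law $G$ for the original slit.

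The replacement matters only if a hull through the original slit reaches the boundary of the lens. The probability of this tends to zero as the lens grows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:2}}

Choose a lens containing all bonds and vertices involved in the event. Two vertices are connected if and only if no hull separates them. The event is therefore determined by the rhombi in the lens and by the link pattern outside it. This pattern is independent of those rhombi, and by Theorem~\ref{thm:1} its law is $\mathbf R^{-1}G_{\rm slit}$. So the probability is a finite sum. The inverse of a rhombus $p+(1-p)e_i$ is $p^{-1}(1-(1-p)e_i)$, which is $2-e_i$ on the square lattice. Hence it suffices to consider the link pattern probabilities of a slit.

Write the sines in \eqref{formula} as exponentials. Counting factors of $\ii=\omega^3$ shows that $\omega^{-m}G$ is a rational function of the $\e^{\ii u_k}$ over $\mathbb Q(\omega^2)$. By \eqref{embed} the same holds for each $P(\pi)$.

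On the triangular and honeycomb lattices we may take $u_k\in\{0,\lambda/3,2\lambda/3\}$, after a common shift. Then $P(\pi)\in\mathbb Q(\e^{\ii\pi/9})\cap\mathbb R=\mathbb Q(p_c)$. Vertices on a diagonal of $\mathbb Z^2$ lie on a straight slit, whose link pattern determines their connections. In that case we may take all $u_k=0$, so $P(\pi)\in\mathbb Q$.

It remains to bound the denominators on the square lattice, where we take $u_k\in\{0,\lambda/2\}$. Let $\mathcal O=\mathbb Z[\frac12,\omega]$. The merged poles, and likewise the labels, fall into two classes modulo $\lambda$. At a pole $\alpha_0$ use the coordinate $s$ defined by $\e^{\ii(\alpha-\alpha_0)}=1+\sqrt3\,s$. Then $d\alpha/ds$ is $\sqrt3$ times a unit of $\mathcal O[[s]]$. A sine in $f_a$ from the same class as $\alpha_0$ is $\sqrt3$ or $\sqrt3\,s$ times a unit. A sine from the other class is a unit. A two-body sine with both variables in one class is divisible by $\sqrt3$.

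If a class contains $n$ labels and $r$ variables, it therefore contributes $\sqrt3$ to a power of at least
\[
n(n+1)+r(r-1)+r-r(2n+1)=(n-r)(n-r+1)\ge0 .
\]
The four terms come from the prefactor, the two-body factors, the measure and the $f_a$. Thus all components of $G$ lie in $\mathcal O$, and $P(\pi)\in\mathcal O\cap\mathbb R=\mathbb Z[\frac12,\sqrt3]$. The rational elements of this ring are dyadic. \qed

\section{Conclusion}

We have determined all local connection probabilities of critical bond percolation on the three classical planar lattices. One formula covers the three cases, and the lattice enters it only through the directions of the sides of a slit.

The formula is a finite sum whose length grows quickly with $m$, and we have not extracted its large distance asymptotics. Nor does it settle Romik's conjecture \cite{Romik}, which concerns an infinite slit and would need a version of the argument with a boundary. An extension to other random-cluster models would need substitutes for the norm \eqref{norm} and for the trivial eigenvalue of the transfer matrix.

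\appendix

\section{Norms of one and two rows}\label{ap:norm}

\paragraph{One row.}
A row is the product of $L$ operators $R(u)$ which share a horizontal space $\mathbb C^2$. The factors $\e^{\pm\ii u}$ in \eqref{sixv} occur when the horizontal spin is raised or lowered. They telescope along the row to a factor of modulus at most $\e^{|\Im u|}$, and we remove them.

What remains of $R(u)$ is unitary for $\Re u=0$. Transposition in the horizontal space interchanges the entries $\sin(\lambda-u)$ and $\sin u$, and gives a unitary operator for $\Re u=\lambda$. The transposed row is the product of the transposed factors in reverse order. So on both boundary lines of $S$, each entry of the row is an operator of norm at most one on $(\mathbb C^2)^{\otimes L}$. The entries are rational in $\e^{\ii u}$, and the Phragm\'en-Lindel\"of principle extends the bound to $S$.

\paragraph{Two rows.}
Put $v=u-\lambda$. One column of the top two rows of $X$ is
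\[
R_1(v)R_2(v+\lambda):\ (\mathbb C^2)^{\otimes2}\otimes\mathbb C^2\to\mathbb C^2\otimes(\mathbb C^2)^{\otimes2}.
\]
It preserves the arc in the horizontal space $(\mathbb C^2)^{\otimes2}$. Hence $Y$ involves only the operator induced on the quotient by the arc. Use the basis $\up\up$, $\omega^{-1}\up\dn$, $\dn\dn$ of this quotient. Raising and lowering the horizontal spin now produce factors $\e^{\pm\ii(v+\lambda/2)}$. These telescope to at most $\e^{2|\Im v|}$, and we remove them.

A direct calculation from \eqref{sixv} shows that the induced operator is then
\[
\frac{\sin v}{\sin(\lambda+v)\sin(\lambda-v)}
\]
times the direct sum of two $1\times1$ blocks $-\sin(\lambda-v)$ and the two blocks
\[
\begin{pmatrix}\sin(\lambda+v)&\pm\sin\lambda\\ \mp\sin\lambda&-\sin v\end{pmatrix}.
\]
For $v=-\lambda/2+\ii t$ the two diagonal entries are complex conjugates, and
\[
|\sin v|^2+\sin^2\lambda=\cosh^2t=|\sin(\lambda-v)|^2 .
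\]
The induced operator is therefore unitary on this line. Transposition in the horizontal space interchanges $\sin(\lambda+v)$ and $-\sin(\lambda-v)$, and gives a unitary operator for $\Re v=\lambda/2$.

As before, each entry of the product over $L$ columns has norm at most one for $|\Re v|\le\lambda/2$. It also vanishes to order $L$ at $v=0$. Since $\tan\frac32v$ maps this strip onto the unit disc, the Schwarz lemma bounds its norm by $|\tan\frac32v|^L$.

\section{Null solutions of size two}\label{ap:two}

Let $m=2$. On two legs put $c=c_1$ and $\tilde c=c_1\rho=\ii\bra{\up\dn}-\ii\bra{\dn\up}$. Define
\[
k_0=c\,c_3H,\qquad k_1=\tilde c\,c_1H,\qquad k_3=\tilde c\,c_3H .
\]
We show that $k_0$ vanishes identically, which gives $\kappa=0$ in \eqref{kappa}.

In components,
\[
k_0+k_1+k_3=\sqrt3\,\big(\omega H_{\up\dn\up\dn}+\omega^{-1}H_{\dn\up\dn\up}\big).
\]
This is zero, because $c_3\rho H=0$ gives $H_{\dn\up\dn\up}=H_{\up\up\dn\dn}$, and $c_2H=0$ gives $\omega H_{\up\dn\up\dn}+\omega^{-1}H_{\up\up\dn\dn}=0$. Applying $\tilde c$ to \eqref{star} gives a second relation,
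\[
\sin x\;k_0+\sin(\lambda-x)\,k_1-\sin(\lambda+x)\,k_3=0 .
\]
Together they imply, for some meromorphic function $f$,
\[
(k_0,k_1,k_3)=f(x)\,\big(\cos x,\,-\cos(x-\lambda),\,-\cos(x+\lambda)\big).
\]
From \eqref{step} and $c_2H=0$ we find
\[
k_0(x-\lambda)=\tilde c\,c_2R_1(-x)H(x)=\frac{\sin x}{\sin(x-\lambda)}\,k_1(x).
\]
Hence $k_3-k_1=\sqrt3\,f(x)\sin x$ changes sign under $x\to x-\lambda$. As a function of $u_2$ it is holomorphic near $S$, so it is a Fourier series in odd powers of $\e^{3\ii u_2}$. The bound $O(\e^{|\Im u_2|/2})$ forces every coefficient to vanish. Thus $f=0$ and $k_0=0$.

\begin{thebibliography}{99}

\bibitem{DKLM} H.~Duminil-Copin, K.K.~Kozlowski, P.~Lammers and I.~Manolescu, \textit{Gaussian free field convergence of the six-vertex model with $-1\le\Delta\le-\frac12$}, arXiv:2603.06268.

\bibitem{OAI} OpenAI, \textit{Conformal limits of critical square-lattice random-cluster interfaces}, preprint (2026), github.com/openai/math.

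\bibitem{dGNP} J.~de Gier, B.~Nienhuis and A.~Ponsaing, \textit{Exact spin quantum Hall current between boundaries of a lattice strip}, arXiv:1004.4037.

\bibitem{GLR} I.A.~Gruzberg, A.W.W.~Ludwig and N.~Read, \textit{Exact exponents for the spin quantum Hall transition}, Phys. Rev. Lett. \textbf{82} (1999), 4524.

\bibitem{MN} S.~Mitra and B.~Nienhuis, \textit{Exact conjectured expressions for correlations in the dense O(1) loop model on cylinders}, J. Stat. Mech. (2004), P10006.

\bibitem{HBZD} H.~Hu, H.W.J.~Bl\"ote, R.M.~Ziff and Y.~Deng, \textit{Short-range correlations in percolation at criticality}, Phys. Rev. E \textbf{90} (2014), 042106.

\bibitem{Cantini} L.~Cantini, \textit{Finite size emptiness formation probability of the XXZ spin chain at $\Delta=-1/2$}, J. Phys. A \textbf{45} (2012), 135207.

\bibitem{Romik} D.~Romik, \textit{Connectivity patterns in loop percolation I: the rationality phenomenon and constant term identities}, Commun. Math. Phys. \textbf{330} (2014), 499--538.

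\bibitem{JM} M.~Jimbo and T.~Miwa, \textit{Quantum KZ equation with $|q|=1$ and correlation functions of the XXZ model in the gapless regime}, J. Phys. A \textbf{29} (1996), 2923--2958.

\bibitem{KMST} N.~Kitanine, J.M.~Maillet, N.A.~Slavnov and V.~Terras, \textit{Exact results for the $\sigma^z$ two-point function of the XXZ chain at $\Delta=1/2$}, J. Stat. Mech. (2005), L09002.

\bibitem{RSZ} A.V.~Razumov, Yu.G.~Stroganov and P.~Zinn-Justin, \textit{Polynomial solutions of qKZ equation and ground state of XXZ spin chain at $\Delta=-1/2$}, J. Phys. A \textbf{40} (2007), 11827.

\bibitem{BJMST} H.~Boos, M.~Jimbo, T.~Miwa, F.~Smirnov and Y.~Takeyama, \textit{Reduced qKZ equation and correlation functions of the XXZ model}, Commun. Math. Phys. \textbf{261} (2006), 245--276.

\bibitem{AK} B.~Aufgebauer and A.~Kl\"umper, \textit{Finite temperature correlation functions from discrete functional equations}, J. Phys. A \textbf{45} (2012), 345203.

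\bibitem{GM} G.R.~Grimmett and I.~Manolescu, \textit{Bond percolation on isoradial graphs: criticality and universality}, Probab. Theory Relat. Fields \textbf{159} (2014), 273--327.

\bibitem{DZZ} P.~Di Francesco, P.~Zinn-Justin and J.-B.~Zuber, \textit{Sum rules for the ground states of the O(1) loop model on a cylinder and the XXZ spin chain}, J. Stat. Mech. (2006), P08011.

\end{thebibliography}
\end{document}
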